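\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt,label=(\roman*)}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcX}{\mathcal X}
\newcommand{\mcY}{\mathcal Y}
\title{No Monotone Update Scheme is Polynomial on Turn-Based Deterministic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deterministic Markov decision processes are solved by short dynamic programs built from minima, sums and multiplications by positive constants. We prove that turn-based deterministic zero-sum games are not. The result covers every monotone update scheme, that is, every straight-line program whose operations are nondecreasing in their two arguments. For discounted games with $n$ states and costs in $[-1,1]$, such a scheme needs $2^{n^{1/3-o(1)}}$ operations to approximate the value within $1/8$. Every smaller scheme needs $\Omega(1/(1-\gamma))$ sequential steps at discount $\gamma$, which value iteration matches up to logarithmic factors. A superpolynomial bound remains true when all costs lie in $\{-1,0,1\}$. For long-run average costs, deciding the sign of the value requires monotone real circuits, and monotone Boolean circuits, of size $2^{n^{1/3-o(1)}}$. These games are now known to be solvable in polynomial time, and our bounds show that a polynomial algorithm for them cannot be a monotone scheme.
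\end{abstract}

\section{Introduction}\label{sec:intro}

In a turn-based deterministic zero-sum game (TBDG), two players move a token along the actions of a finite directed graph, and the owner of the current state picks the next action. Player~1 wants the discounted or long-run average cost to be small, and Player~2 wants it to be large. This is the deterministic, perfect-information case of the stochastic games of Shapley~\cite{shapley}. With a single player it is a deterministic Markov decision process (MDP).

Two classical approaches are strongly polynomial on deterministic MDPs, whatever the discount factor. One is pivoting, as Post and Ye~\cite{postye} proved for Dantzig's rule. The other is dynamic programming, as in the algorithms of Karp~\cite{karp} and of Madani, Thorup, and Zwick~\cite{mtz}. Both approaches extend to forward games, in which no cycle contains states of both players. For pivoting this is a theorem of Mei, Sun, and Ye~\cite{meisunye}, and for dynamic programming we recall the short argument in Section~\ref{sec:prelim}.

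On general TBDGs, the classical bounds depend on the numerical data. Value iteration and strategy iteration are polynomial in the horizon $1/(1-\gamma)$~\cite{hmz}, and the dynamic programs for mean-payoff games are polynomial in the largest cost~\cite{zp,brim}. Very different algorithms removed this dependence in 2026. OpenAI~\cite{openai} and Soleymani and Farina~\cite{sf} gave quasipolynomial algorithms. A recursive price search of OpenAI then solved mean-payoff games in strongly polynomial time, and Fearnley used it for $\ell_\infty$-contractions, which include discounted games. Comin~\cite{comin} describes these results and, using searches of Hajiaghayi and Mittal, derives the bound $O(m+n^{58.70})$ for mean-payoff games with $n$ states and $m$ actions. The size of this exponent makes it natural to ask whether one of the two classical approaches could do the same job.

For pivoting there are many negative results. Friedmann~\cite{friedmann} treated the standard strategy-improvement rules, and Disser et al.~\cite{disser} treated classes of ranking-based rules. Mei~\cite{mei} showed that simple strategy iteration with Dantzig's rule is exponential on TBDGs and superpolynomial with unit weights (see also~\cite{qiaoyao}), and asked what other pivot rules and update schemes can achieve. For dynamic programming, the known barriers concern particular frameworks. Czerwi\'nski et al.~\cite{czerwinski} proved a quasipolynomial bound for parity-game algorithms based on separating automata. Fijalkow, Gawrychowski, and Ohlmann~\cite{fgo} proved an exponential bound for mean-payoff algorithms based on universal graphs. The bound of Goyal and Grand-Cl\'ement~\cite{goyal} concerns methods that see only the Bellman operator, and it uses more states than iterations. None of these results excludes a polynomial dynamic program with a better choice of subproblems.

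In this paper, we exclude all such programs. The only property we use is that each update is nondecreasing in the values it reads. The program may store any number of auxiliary values, and it may be designed for the given graph and discount factor. Our contributions are as follows.
\begin{itemize}
\item For every $h\geq2$, we construct a game graph with $n=\Theta(h^3\log^2h)$ states. Every monotone scheme that approximates its discounted value within $1/8$, for costs in $[-1,1]$, has more than $2^{h-1}$ operations or more than $1/(8(1-\gamma))$ sequential steps. For a discount factor with $O(h)$ bits, it therefore has $2^{n^{1/3-o(1)}}$ operations.
\item With costs in $\{-1,0,1\}$, we prove a lower bound of $2^{\Omega(n^{1/14})}$ operations.
\item For long-run average costs, we prove that deciding the sign of the value requires monotone circuits of size $2^{n^{1/3-o(1)}}$. This also holds for Boolean circuits that read the binary digits of the costs. Mean-payoff games thus exhibit the exponential gap between monotone and general circuits that Tardos~\cite{tardos} first found for a different function.
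\end{itemize}
To the best of our knowledge, these are the first superpolynomial lower bounds for arbitrary monotone circuits that solve discounted or mean-payoff games.

The proof builds on work in circuit complexity. Our schemes are the monotone real circuits of Pudl\'ak~\cite{pudlak} and of Haken and Cook~\cite{hakencook}. We descend through the circuit as in the lifting theorem of Garg et al.~\cite{ggks}, which goes back to Raz and McKenzie~\cite{rm}. We use the dense sets of G\"o\"os et al.~\cite{glmwz}, and we apply the spread lemma as proposed by Lovett et al.~\cite{lmmpz}. Those arguments hide a small value in a polynomial-size table. We need to hide a counter with exponentially many values, and the new step is to split it into a table entry known to one player and an offset known to the other. Both parts enter the game as potentials. Size--depth trade-offs in which the depth exceeds the number of inputs, as it can here, were first proved for other functions in~\cite{gmrs,rfjnp}.

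Section~\ref{sec:prelim} defines monotone update schemes and records what they can do. Section~\ref{sec:real} gives the construction and the main lower bound. Section~\ref{sec:unit} treats unit weights, Section~\ref{sec:mean} treats long-run average costs, and Section~\ref{sec:conclusion} discusses the limits of the results.

\section{Preliminaries and monotone update schemes}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$. Logarithms have base two unless written $\ln$, and vectors are compared componentwise. For a tuple $\xi$ and a set $I$ of indices, $\xi_I$ is the restriction of $\xi$ to $I$.

\begin{definition}[TBDG]
A TBDG has a set $\mcS=\mcS^1\cup\mcS^2$ of $n$ states, divided between Players~1 and~2, and a set of $m$ actions. Each state $s$ has a nonempty set $\mcA_s$ of actions. An action $e\in\mcA_s$ has a cost $c_e\in\rr$ and a successor $e^+\in\mcS$. A play $e_0,e_1,\ldots$ has discounted cost $\sum_k\gamma^kc_{e_k}$, where $\gamma\in(0,1)$, and long-run average cost $\liminf_{K}K^{-1}\sum_{k<K}c_{e_k}$. Player~1 minimizes and Player~2 maximizes.
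\end{definition}

For both objectives, the game has a value at every state and both players have optimal positional strategies~\cite{shapley,zp}. We denote the discounted value by $v^*_s$ and the long-run average value by $g^*_s$. The vector $v^*$ is the unique fixed point of the Bellman operator
\[
(Tv)_s=\min_{e\in\mcA_s}\{c_e+\gamma v_{e^+}\}\quad\forall s\in\mcS^1,\qquad
(Tv)_s=\max_{e\in\mcA_s}\{c_e+\gamma v_{e^+}\}\quad\forall s\in\mcS^2.
\]
Both $v^*_s$ and $g^*_s$ are nondecreasing functions of the costs. We ask how hard it is to compute them by nondecreasing operations.

\begin{definition}[Monotone update scheme]\label{def:scheme}
A monotone update scheme with finitely many real inputs is a sequence of operations $g_1,\ldots,g_S$. Each operation applies a function $\rr^2\to\rr$ that is nondecreasing in both arguments to two values, each of which is an input or the result of an earlier operation. The output is the result of $g_S$. The \emph{size} is $S$. The \emph{depth} is the largest number of operations on a chain in which each operation reads the previous one.
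\end{definition}

The functions in Definition~\ref{def:scheme} need not be continuous or computable, and they may all be different. The whole scheme may depend on the graph, the owners of the states and $\gamma$. Only the costs are inputs. The depth never exceeds the size.

A minimum, maximum or nonnegative combination of $r$ values takes $O(r)$ operations and depth $O(\log 2r)$. The definition therefore includes Jacobi and Gauss--Seidel value iteration, their averaged and anchored variants, soft minima and maxima, rounding, truncation, changes of discount between sweeps, and min-plus matrix products. It also includes the progress-measure iterations of~\cite{brim,fgo} when they are run in full sweeps. Choosing the next state from the data does not help those iterations, since $K$ updates in any order are dominated by $K$ full sweeps. Finally, a Boolean circuit with AND and OR gates is a monotone scheme on inputs in $\{0,1\}$.

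The following upper bounds are standard. They serve as benchmarks for our results.

\begin{proposition}\label{prop:upper}
Let $H=1/(1-\gamma)$.
\begin{enumerate}
\item For every TBDG with costs in $[-1,1]$, a monotone scheme of size $O(mH\log 2H)$ and depth $O(H\log 2H\log 2m)$ approximates $v^*_s$ within $1/8$.
\item If no cycle contains states of both players, a monotone scheme of size $O(n^2m)$ computes $v^*_s$ exactly for all real costs. The same is true for $g^*_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Starting from zero, $k$ applications of $T$ leave an error of at most $\gamma^kH$. Taking $k=\lceil H\ln(8H)\rceil$ proves~(i).

In~(ii), every strongly connected component has a single owner. Process the components in reverse topological order, and consider a component $C$ of Player~1. The other case is symmetric. For $k\leq|C|$ and $s,t\in C$, compute the least discounted cost $d_k(s,t)$ of a $k$-step walk from $s$ to $t$ by the Bellman--Ford recursion. Set $y_s=\min_kd_k(s,s)/(1-\gamma^k)$ on $C$ and $y=v^*$ on the components already processed. Then perform $|C|$ sweeps of the update
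\[
y_s\leftarrow\min\Bigl\{y_s,\ \min_{e\in\mcA_s}\{c_e+\gamma y_{e^+}\}\Bigr\},\qquad s\in C.
\]
Undefined terms are omitted, and which terms are undefined depends only on the graph. Every $y_s$ is a cost that Player~1 can guarantee, so $y_s\geq v_s^*$. An optimal positional strategy leaves $C$ or reaches its cycle within $|C|$ steps, so equality holds at the end. For $g^*$, use undiscounted walks, divide $d_k(s,s)$ by $k$, and replace $c_e+\gamma y_{e^+}$ by $y_{e^+}$.
\end{proof}

The main lower bound uses one external result. A random set $A$ is called \emph{$\kappa$-spread} if $\Pr[B\subseteq A]\leq\kappa^{-|B|}$ for every fixed set $B$. A \emph{$\delta$-random subset} of $\Omega$ contains each element independently with probability $\delta$. The next lemma is the spread form of the main theorem of Frankston, Kahn, Narayanan, and Park~\cite{fknp}.

\begin{lemma}[Spread lemma]\label{lem:spread}
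There is an absolute constant $C_0\geq1$ with the following property. Let $A$ be a $\kappa$-spread random subset of a finite set $\Omega$ with $|A|\leq\ell$ always, where $\ell\geq2$. If $\delta=C_0(\log\ell)/\kappa\leq1$, then a $\delta$-random subset of $\Omega$ contains some set in the support of $A$ with probability at least $1/2$.
\end{lemma}

\section{The lower bound with unrestricted costs}\label{sec:real}

We construct a graph with two families of cost vectors. Player~1 can keep the cost low in the first family, and Player~2 can keep it high in the second. A scheme that computes the value must give a smaller output on every member of the first family than on every member of the second. By monotonicity, this strict inequality can be traced back from the output to an input. We steer this descent so that the two cost vectors never differ in the required direction at the input that is reached. A counter rises by at most one at each step of the descent, and we can continue until it overflows.

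\subsection{The construction of the counterexample}\label{subsec:construction}

Fix an integer $h\geq2$ and let $N=12h$. Let $M$ be the smallest positive integer such that
\begin{equation}\label{eq:parameters}
M\geq8C_0R\log(2h),\qquad\text{where}\quad R=1+\lceil h\log(2NM+2)\rceil.
\end{equation}
Then $M=\Theta(h\log^2h)$. We also set $p=(2NM+2)^{-h}$, so that $2^{-R}<p$.

The graph $\mcG_h$ has $N$ \emph{groups}, and group $i$ consists of $M$ states $a_{i,x}$, $x\in[M]$. From $a_{i,x}$, Player~2 names the next group $j$ by moving to a state $b_{i,x,j}$. Player~1 then chooses a state $a_{j,y}$ of that group. We call these two moves a \emph{round}. Only the second move has a cost, and we denote it by $e=(i,x,j,y)$ and call it a \emph{variable action}. The play starts at a state $s_0$, from which Player~1 enters group~$1$. Table~\ref{tab:graph} lists all actions. There are $n=1+NM+N^2M=\Theta(h^3\log^2h)$ states.

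\begin{table}[H]
\centering
\begin{tabular}{lccc}
\toprule
State & Owner & Successors & Cost\\
\midrule
$s_0$ & Player~1 & $a_{1,y}$, $y\in[M]$ & $0$\\
$a_{i,x}$ & Player~2 & $b_{i,x,j}$, $j\in[N]$ & $0$\\
$b_{i,x,j}$ & Player~1 & $a_{j,y}$, $y\in[M]$ & $c_{(i,x,j,y)}$\\
\bottomrule
\end{tabular}
\caption{The graph $\mcG_h$, where $i,j\in[N]$ and $x\in[M]$.}\label{tab:graph}
\end{table}

Fix an integer $W\geq1$. A \emph{label} is an integer in $[-2W,2W]$ or one of two symbols $\bot$ and $\top$. The symbols mark actions that will not be used. We define two families of labelings of the variable actions.

A \emph{selector} is a tuple $\xi=(x_i,u_i)_{i\in[N]}$ in $\mcX=([M]\times[W])^N$. It picks one state $a_{i,x_i}$ and one offset $u_i$ in each group. Its labeling is
\begin{equation}\label{eq:low}
c^\xi_{(i,x,j,y)}=\begin{cases}u_i-u_j-1,&x=x_i\text{ and }y=x_j,\\ \top,&\text{otherwise}.\end{cases}
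\end{equation}
A \emph{table} $\eta$ assigns an entry $(w_{i,x},t_{i,x})\in\Sigma=[2W]\times[N]$ to each \emph{position} $(i,x)\in[N]\times[M]$. Let $\mcY$ be the set of tables. The labeling of $\eta$ is
\begin{equation}\label{eq:high}
c^\eta_{(i,x,j,y)}=\begin{cases}w_{i,x}-w_{j,y},&j=t_{i,x},\\ \bot,&\text{otherwise}.\end{cases}
\end{equation}

\begin{lemma}\label{lem:values}
Let $\beta\in(0,1)$, and denote the labels met in the successive rounds of a play from $s_0$ by $c_0,c_1,\ldots$.
\begin{enumerate}
\item Under $c^\xi$, Player~1 can ensure that all $c_k$ are integers, that their average tends to $-1$, and that $\sum_k\beta^kc_k\leq W-1-1/(1-\beta)$.
\item Under $c^\eta$, Player~2 can ensure that all $c_k$ are integers, that their average tends to $0$, and that $\sum_k\beta^kc_k\geq1-2W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For numbers $r_0,r_1,\ldots$ in an interval of length $B$, the partial sums of $r_k-r_{k+1}$ are bounded, and
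\[
\sum_{k\geq0}\beta^k(r_k-r_{k+1})=r_0-(1-\beta)\sum_{k\geq0}\beta^kr_{k+1}\in[-B,B].
\]
In~(i), Player~1 always enters group $j$ at $a_{j,x_j}$. Then $c_k=r_k-r_{k+1}-1$, where $r_k\in[W]$ is the offset of the $k$th group visited. In~(ii), Player~2 always names the group $t_{i,x}$ at $a_{i,x}$. Then $c_k=r_k-r_{k+1}$, where $r_k\in[2W]$ is the number $w_{i,x}$ at the $k$th position visited.
\end{proof}

The results of the later sections differ only in how labels are presented to the scheme.

\begin{definition}[Encoding and separation]
An \emph{encoding} is a map $\phi$ from labels to $\rr^r$, for some $r\geq1$, such that $\phi(\bot)\leq\phi(c)\leq\phi(\top)$ for every label $c$. Consider a monotone scheme whose inputs are the coordinates of $\phi(c_e)$ for all variable actions $e$. For an input or operation $g$, write $g(\xi)$ and $g(\eta)$ for its values under $c^\xi$ and $c^\eta$. The scheme \emph{separates} if $g_S(\xi)<g_S(\eta)$ for all $\xi\in\mcX$ and $\eta\in\mcY$.
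\end{definition}

An encoding need not be monotone on the integer labels. In particular, it may list their binary digits.

\subsection{Consistent pairs and their extensions}\label{subsec:pairs}

A pair $(\xi,\eta)$ determines a \emph{counter} and a \emph{target} for each group $i$, namely
\[
z_i=w_{i,x_i}-u_i,\qquad t_i=t_{i,x_i}.
\]
For $J\subseteq[N]$, their values on $J$ depend only on $\xi_J$ and on the entries of $\eta$ at the positions $P(\xi,J)=\{(i,x_i):i\in J\}$.

\begin{definition}[Consistency]
The pair $(\xi,\eta)$ is \emph{$k$-consistent on $J$} if
\begin{enumerate}[label=(C\arabic*)]
\item $0\leq z_i<k$ for all $i\in J$;
\item the targets $t_i$, $i\in J$, are distinct;
\item $z_{t_i}=z_i+1$ whenever $i\in J$ and $t_i\in J$.
\end{enumerate}
\end{definition}

Consistency on $J$ implies consistency on every subset of $J$. No pair is consistent on all of $[N]$, because following the targets eventually closes a cycle. However, a consistent pair reveals no contradiction on the actions between the groups of $J$.

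\begin{lemma}\label{lem:input}
Let $e=(i,x,j,y)$. If $(\xi,\eta)$ is $k$-consistent on $\{i,j\}$ for some $k$, then $\phi(c^\xi_e)\geq\phi(c^\eta_e)$ for every encoding $\phi$.
\end{lemma}

\begin{proof}
This is immediate if $c_e^\xi=\top$ or $c_e^\eta=\bot$. Otherwise $x=x_i$, $y=x_j$ and $j=t_i$. By (C3),
\[
c_e^\eta=(u_i+z_i)-(u_j+z_j)=u_i-u_j-1=c_e^\xi.\qedhere
\]
\end{proof}

We will need sets of pairs that agree on a few groups and are flexible on the others.

\begin{definition}[Dense and large sets]
A nonempty set $X\subseteq\mcX$ is \emph{dense outside $J$} if its members agree on $J$ and, for every $I\subseteq[N]\setminus J$, no value of $\xi_I$ is shared by more than a fraction $(2/(MW))^{|I|}$ of its members. A set $Y\subseteq\mcY$ is \emph{large at} a set $P$ of positions if its members have the same entries on $P$ and $Y$ contains at least a fraction $p$ of all tables with these entries.
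\end{definition}

The next lemma shows that almost every selector is the maximum of a given function on a dense set, and almost every table is its minimum on a large set.

\begin{lemma}\label{lem:prune}
Let $\mcX'\subseteq\mcX$ and $\mcY'\subseteq\mcY$, and let $g$ be a real function on selectors and tables.
\begin{enumerate}
\item All but at most $2^{-h}|\mcX|$ selectors $\xi\in\mcX'$ have the following property. There are a set $J$ with $|J|\leq h$ and a set $X\subseteq\mcX'$, dense outside $J$, such that $\xi\in X$ and $g\leq g(\xi)$ on $X$.
\item All but at most $2^{-h}|\mcY|$ tables $\eta\in\mcY'$ have the following property. For every set $P$ of at most $h$ positions, the set $\{\eta'\in\mcY':\eta'_P=\eta_P,\ g(\eta')\geq g(\eta)\}$ is large at $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E$ be the set of selectors in $\mcX'$ without the property, and suppose that $|E|>2^{-h}|\mcX|$. Choose $J$ of maximum cardinality such that, for some $\alpha$, the set $X=\{\xi\in E:\xi_J=\alpha\}$ satisfies
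\[
|X|\geq\Bigl(\frac{2}{MW}\Bigr)^{|J|}|E|.
\]
Such a choice exists because $J=\emptyset$ qualifies. Since $|X|\leq(MW)^{-|J|}|\mcX|$, we have $2^{|J|}|E|\leq|\mcX|$, and hence $|J|\leq h$. If a nonempty set $I$ violated the density of $X$ outside $J$, then $J\cup I$ would also qualify. So $X$ is dense outside $J$. A member of $X$ that maximizes $g$ then has the property, although it belongs to $E$. This is a contradiction.

(ii) Fix $P$ and a tuple $\alpha$ of entries on $P$. Suppose that some tables with $\eta_P=\alpha$ fail the requirement for $P$, and take one of them that minimizes $g$. The set in~(ii) for this table contains all of them, and it is not large. So they form less than a fraction $p$ of the tables with $\eta_P=\alpha$. Summing over $\alpha$, at most $p|\mcY|$ tables fail for $P$. There are at most $(NM+1)^h$ choices of $P$, and $(NM+1)^hp=2^{-h}$.
\end{proof}

We next adapt the spread lemma to tables. A \emph{partial table} assigns entries to some of the positions. We regard it as a set of pairs (position, entry).

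\begin{lemma}\label{lem:table}
Let $Q$ be a set of positions. Let $A$ be a random partial table that uses at most $2h$ positions, all in $Q$, and that is $\kappa$-spread with $\kappa=M|\Sigma|/8$. Then a uniformly random map $Q\to\Sigma$ extends some partial table in the support of $A$ with probability greater than $1-p$.
\end{lemma}

\begin{proof}
Say that a subset of $Q\times\Sigma$ \emph{succeeds} if it contains a member of the support of $A$. Let $\delta=C_0\log(2h)/\kappa$. By~\eqref{eq:parameters}, $R\delta\leq1/|\Sigma|$. By Lemma~\ref{lem:spread}, the union of $R$ independent $\delta$-random subsets succeeds with probability at least $1-2^{-R}$. This union is a $\delta'$-random subset with $\delta'\leq R\delta$. Hence a $(1/|\Sigma|)$-random subset $Z$ succeeds with probability at least $1-2^{-R}>1-p$.

Now process the positions one at a time. At position $q$, replace the entries that $Z$ has there by a single independent uniform entry. We claim that this does not lower the probability of success. Condition on the entries at all other positions. If they already give success, there is nothing to prove. Otherwise, since each partial table has at most one entry at $q$, there is a set $V\subseteq\Sigma$ such that success occurs exactly when some entry at $q$ lies in $V$. This has probability at most $|V|/|\Sigma|$ before the replacement, by the union bound, and exactly $|V|/|\Sigma|$ afterwards. After the last replacement, $Z$ is a uniformly random map.
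\end{proof}

The following lemma is the central step. It extends consistency to new groups, even when the choice of these groups depends on the selector.

\begin{lemma}\label{lem:extend}
Let $|J|\leq h$ and $0\leq k\leq W$. Let $X\subseteq\mcX$ be dense outside $J$, and let $Y\subseteq\mcY$ be large at $P(\xi,J)$, a set that is the same for all $\xi\in X$. Suppose that the pairs in $X\times Y$ are $k$-consistent on $J$. Let $K$ assign to each $\xi\in X$ a set $K(\xi)$ of at most $2h$ groups. Then some pair $(\xi,\eta)\in X\times Y$ is $(k+1)$-consistent on $K(\xi)$.
\end{lemma}

\begin{proof}
All pairs in $X\times Y$ have the same counters $z_i$ and targets $t_i$ for $i\in J$. For $j\notin J$, define the desired counter
\[
\bar z_j=\begin{cases}z_i+1,&j=t_i\text{ for some }i\in J,\\0,&\text{otherwise}.\end{cases}
\]
This is well defined by (C2), and $0\leq\bar z_j\leq k\leq W$ by (C1).

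Draw $\xi$ uniformly from $X$ and let $L=K(\xi)\setminus J$. Then draw a uniformly random injection $j\mapsto\bar t_j$ from $L$ into the complement of $J\cup\{t_i:i\in J\}\cup L$. This complement has at least $N-4h=8h$ elements. Define the partial table
\[
A=\bigl\{\bigl((j,x_j),\,(u_j+\bar z_j,\ \bar t_j)\bigr):j\in L\bigr\}.
\]
Its entries lie in $\Sigma$, because $1\leq u_j+\bar z_j\leq2W$.

Suppose that $\eta\in Y$ extends $A$. Then $z_j=\bar z_j$ and $t_j=\bar t_j$ for $j\in L$. Conditions (C1), with $k+1$ in place of $k$, and (C2) hold on $J\cup L$ by construction. Condition (C3) holds for $i\in J$ by assumption if $t_i\in J$, and by the definition of $\bar z$ if $t_i\in L$. It is vacuous for $i\in L$, whose targets lie outside $J\cup L$. So $(\xi,\eta)$ is $(k+1)$-consistent on $J\cup L\supseteq K(\xi)$. It remains to show that some table in $Y$ extends some member of the support of $A$.

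Let $B$ be a fixed set of $r$ pairs (position, entry). The event $B\subseteq A$ is impossible unless $r\leq2h$ and the positions lie in $r$ distinct groups outside $J$. In that case it determines $(x_j,u_j)$ on these groups, since the numbers $\bar z_j$ do not depend on $\xi$. By density, $\xi$ takes these values with probability at most $(2/(MW))^r$. Given $\xi$, the injection takes $r$ prescribed values with probability at most $(8h-r)^{-r}\leq(2/N)^r$. Therefore
\[
\Pr[B\subseteq A]\leq\Bigl(\frac{4}{MWN}\Bigr)^r=\Bigl(\frac{8}{M|\Sigma|}\Bigr)^r.
\]

Apply Lemma~\ref{lem:table} with $Q=([N]\setminus J)\times[M]$. Among the tables with the common entries of $Y$ on $P(\xi,J)$, the restriction to $Q$ is uniformly distributed. So more than a fraction $1-p$ of these tables extend a member of the support of $A$. At least a fraction $p$ of them belong to $Y$, and hence some table does both.
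\end{proof}

\begin{remark}\label{rem:offset}
The offsets make the partial table in Lemma~\ref{lem:extend} spread over the entries as well as over the positions. This is why $M$ does not depend on $W$. They cannot be omitted. If all offsets were equal, every integer label in~\eqref{eq:low} would be $-1$, whereas every cycle of integer labels in~\eqref{eq:high} contains a nonnegative one. Rounding each label to its sign class, negative or nonnegative, would then let value iteration separate the families in a number of steps independent of $W$.
\end{remark}

\subsection{The lower bound for discounted games}\label{subsec:lower}

We now carry out the descent.

\begin{theorem}\label{thm:separation}
For all integers $h\geq2$ and $W\geq1$ and every encoding, a separating monotone scheme has size greater than $2^{h-1}$ or depth greater than $W$.
\end{theorem}

\begin{proof}
Suppose that $g_1,\ldots,g_S$ separates, with $S\leq2^{h-1}$ and depth at most $W$.

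Let $\mcX_0=\mcX$ and $\mcY_0=\mcY$. For $l=1,\ldots,S$, apply Lemma~\ref{lem:prune} to $\mcX_{l-1}$, $\mcY_{l-1}$ and $g_l$. Let $\mcX_l\subseteq\mcX_{l-1}$ and $\mcY_l\subseteq\mcY_{l-1}$ consist of the members with the stated properties. For $\xi\in\mcX_l$, fix a set $J_{g_l}(\xi)$ as in Lemma~\ref{lem:prune}(i). Since $S2^{-h}\leq1/2$,
\begin{equation}\label{eq:survivors}
|\mcX_S|\geq|\mcX|/2,\qquad|\mcY_S|\geq|\mcY|/2.
\end{equation}
For an input $g$ that belongs to the action $(i,x,j,y)$, let $J_g(\xi)=\{i,j\}$ for every $\xi$. All these sets have at most $h$ elements.

Give every input the index $0$ and give $g_l$ the index $l$. Say that an input or operation $g$ of index $l$ is \emph{$k$-marked} if some pair $(\xi,\eta)\in\mcX_l\times\mcY_l$ satisfies $g(\xi)<g(\eta)$ and is $k$-consistent on $J_g(\xi)$. By Lemma~\ref{lem:input}, no input is $k$-marked for any $k$.

\emph{The output is $1$-marked.} By~\eqref{eq:survivors}, $\mcX_S$ is dense outside $\emptyset$ and $\mcY_S$ is large at $\emptyset$. Apply Lemma~\ref{lem:extend} with $J=\emptyset$, $k=0$ and $K=J_{g_S}$. It gives a pair in $\mcX_S\times\mcY_S$ that is $1$-consistent on $J_{g_S}(\xi)$. This pair satisfies $g_S(\xi)<g_S(\eta)$ because the scheme separates.

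\emph{If $g_l$ is $k$-marked and $k\leq W$, then one of its arguments is $(k+1)$-marked.} Let $(\xi,\eta)$ be the pair that marks $g_l$, and let $J=J_{g_l}(\xi)$. Let $X\subseteq\mcX_{l-1}$ be the dense set for $\xi$ in Lemma~\ref{lem:prune}(i). Let $Y\subseteq\mcY_{l-1}$ be the large set for $\eta$ and $P(\xi,J)$ in Lemma~\ref{lem:prune}(ii). Every pair $(\xi',\eta')\in X\times Y$ has the same counters and targets on $J$ as $(\xi,\eta)$, so it is $k$-consistent on $J$. It also satisfies
\begin{equation}\label{eq:active}
g_l(\xi')\leq g_l(\xi)<g_l(\eta)\leq g_l(\eta').
\end{equation}
Let $f$ and $f'$ be the arguments of $g_l$. Their indices are at most $l-1$, so $K=J_f\cup J_{f'}$ is defined on $X$. Lemma~\ref{lem:extend} gives a pair $(\xi',\eta')\in X\times Y$ that is $(k+1)$-consistent on both $J_f(\xi')$ and $J_{f'}(\xi')$. If $f(\xi')\geq f(\eta')$ and $f'(\xi')\geq f'(\eta')$, then monotonicity gives $g_l(\xi')\geq g_l(\eta')$, contrary to~\eqref{eq:active}. So one of the two arguments is smaller on $\xi'$ than on $\eta'$. Since $(\xi',\eta')\in\mcX_{l-1}\times\mcY_{l-1}$, that argument is $(k+1)$-marked.

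Start at the output and apply the last claim repeatedly. The $k$th operation visited is $k$-marked, and $k\leq W$ because the depth is at most $W$. The descent therefore continues until it reaches a marked input, which is impossible.
\end{proof}

\begin{theorem}\label{thm:discounted}
Let $h\geq2$ and $7/8\leq\gamma<1$. Suppose that a monotone scheme, whose inputs are the costs of the variable actions of $\mcG_h$, approximates $v^*_{s_0}$ within $1/8$ for all costs in $[-1,1]$. Then its size is greater than $2^{h-1}$ or its depth is greater than $1/(8(1-\gamma))$.
\end{theorem}

\begin{proof}
Let $W=\lfloor1/(8(1-\gamma))\rfloor\geq1$ and $\beta=\gamma^2$. Then $1-\beta\leq2(1-\gamma)\leq1/(4W)$, and in particular $\beta\geq3/4$. Use the encoding $\phi(c)=c/(2W)$, $\phi(\bot)=-1$, $\phi(\top)=1$, and take the encoded labels as costs. A play that meets the labels $c_0,c_1,\ldots$ has discounted cost $\beta\sum_k\beta^k\phi(c_k)$. By Lemma~\ref{lem:values},
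\[
v^*_{s_0}<-\frac{3\beta}{2}\quad\text{under every selector},\qquad v^*_{s_0}>-\beta\quad\text{under every table}.
\]
The two bounds differ by $\beta/2\geq3/8$, so the scheme separates. By Theorem~\ref{thm:separation}, its size exceeds $2^{h-1}$ or its depth is at least $W+1>1/(8(1-\gamma))$.
\end{proof}

The depth bound agrees with Proposition~\ref{prop:upper}(i) up to logarithmic factors. Thus no monotone scheme of size at most $2^{h-1}$ improves substantially on the number of sweeps of value iteration, even when the horizon is far larger than the number of states. Taking $\gamma=1-2^{-h-2}$ gives the following consequence.

\begin{corollary}\label{cor:discounted}
Monotone schemes need $2^{\Omega(n^{1/3}/\log^{2/3}n)}$ operations in the worst case to approximate the value of a discounted TBDG with $n$ states and costs in $[-1,1]$ within $1/8$. This holds for a discount factor with $O(n^{1/3})$ bits.
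\end{corollary}

\begin{remark}\label{rem:extensions}
Corollary~\ref{cor:discounted} is robust in two ways.
\begin{enumerate}
\item A scheme may be allowed to solve deterministic MDPs or forward games exactly, on fixed graphs of polynomial size whose costs are previously computed values. By Proposition~\ref{prop:upper}(ii), each such call can be replaced by polynomially many operations. So there is no polynomial monotone reduction from TBDGs to these classes.
\item A scheme may be drawn at random and be accurate on each instance with probability $2/3$. For $W\leq2^h$, there are $2^{O(NMh)}$ selectors and tables. By the Chernoff and union bounds, the median of $O(NMh)$ independent copies is accurate on all of them with positive probability. A sorting network computes this median with minima and maxima, so randomization saves at most a polynomial factor in size.
\end{enumerate}
\end{remark}

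\section{A superpolynomial lower bound with unit costs}\label{sec:unit}

We now restrict all costs to $\{-1,0,1\}$. Asadi et al.~\cite{asadi} showed that strategy iteration is subexponential under this restriction, and Mei~\cite{mei} showed that Dantzig's rule is still superpolynomial. We borrow from~\cite{mei} the idea of producing costs of very different magnitudes by evaluating one polynomial at several powers of $\gamma$. Here these magnitudes serve as the digits of a number system, and each digit is switched on by a cost in $\{0,1\}$.

\subsection{The construction with unit weights}\label{subsec:unit-construction}

We use the following result, which is Lemma~8 of~\cite{mei} and is based on~\cite{bek,asadi}.

\begin{lemma}\label{lem:polynomial}
Let $h\geq2$ and $D=(8h)^3$. There are a polynomial $F(x)=\sum_{j=0}^Df_jx^j$ with $f_j\in\{-1,0,1\}$, an integer $\rho$ with $8h\leq\rho\leq D$, and a number $\lambda>0$ such that
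\[
\Bigl|\frac{F(1-t)}{\lambda t^\rho}-1\Bigr|\leq2^{D+2}t\qquad\forall\,0<t\leq1/2.
\]
\end{lemma}

Choose the parameters
\begin{equation}\label{eq:unit-parameters}
W=2^{h-1},\qquad\delta=2^{-2D},\qquad\gamma=1-\delta,\qquad\ell=4D^2+1,\qquad d_k=2\rho+k\quad(0\leq k\leq2\rho).
\end{equation}
The game $\widetilde\mcG_h$ is obtained from $\mcG_h$ by replacing each variable action $e$ by a zero-cost action followed by stages $0,1,\ldots,2\rho$. Stage $k$ begins at a new state of Player~1, from which two disjoint paths of $\ell$ actions lead to the beginning of the next stage. The paths of the last stage lead to $e^+$. The internal states of the paths have one action each, and their owner is irrelevant. The costs in stage $k$ are as follows.
\begin{enumerate}
\item On the first path, action number $d_kj+1$ has cost $f_j$ for $0\leq j\leq D$. This is possible because $d_kD+1\leq\ell$.
\item On the second path, the first action has a variable cost $\chi_{e,k}\in\{0,1\}$.
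\end{enumerate}
All other costs are zero. The two paths have discounted costs $F(\gamma^{d_k})$ and $\chi_{e,k}$. A round now consists of $L=2+(2\rho+1)\ell\leq16D^3$ actions. The game has $n=O(N^2M^2D^3)=O(h^{13}\log^4h)$ states.

\subsection{The lower bound with unit weights}\label{subsec:unit-lower}

Let $\omega_k=\gamma^{k\ell}F(\gamma^{d_k})$. We first check that these numbers can represent every label with a small error.

\begin{lemma}\label{lem:digits}
We have $0<F(\gamma^{d_k})<1$ for $0\leq k\leq2\rho$. Moreover, for every integer $c\in[-2W,2W]$, there are $\phi(c)\in\{0,1\}^{2\rho+1}$ and $\varepsilon(c)\in[0,1/4]$ such that
\begin{equation}\label{eq:digits}
\sum_{k=0}^{2\rho}\phi_k(c)\,\omega_k=4\omega_0\bigl(c+2W-\varepsilon(c)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $t=1-\gamma^{d_k}$. Since $d_k\leq4D$, we have $(1-4D\delta)d_k\delta\leq t\leq d_k\delta$. Hence
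\[
1-4D^2\delta\leq\Bigl(\frac{t}{d_k\delta}\Bigr)^\rho\leq1,\qquad1-16D^3\delta\leq\gamma^{k\ell}\leq1,\qquad\Bigl|\frac{F(1-t)}{\lambda t^\rho}-1\Bigr|\leq2^{D+4}D\delta.
\]
As $\delta=2^{-2D}$ and $D\geq4096$, each of the three error terms is less than $1/100$. Thus
\begin{equation}\label{eq:omega}
0.95\leq\frac{\omega_k}{\lambda(d_k\delta)^\rho}\leq1.05.
\end{equation}
In particular, $F(\gamma^{d_k})>0$. Lemma~\ref{lem:polynomial} implies $F(1)=0$, and $|F'|\leq D^2$ on $[0,1]$. So $F(\gamma^{d_k})\leq D^2t\leq4D^3\delta<1$.

By~\eqref{eq:omega},
\[
\frac{\omega_{k+1}}{\omega_k}\leq\frac{21}{19}\Bigl(1+\frac1{2\rho}\Bigr)^\rho<2,\qquad\frac{\omega_{2\rho}}{\omega_0}\geq\frac{19}{21}\,2^\rho\geq16W.
\]
The first inequality gives $\omega_k\leq\omega_0+\sum_{l<k}\omega_l$ by induction on $k$. The second shows that $y=4\omega_0(c+2W)$ lies in $[0,\omega_{2\rho}]$. For $k=2\rho,\ldots,0$, subtract $\omega_k$ from $y$ and set $\phi_k(c)=1$ if the result is nonnegative. Otherwise leave $y$ unchanged and set $\phi_k(c)=0$. After step $k$, the remainder lies in $[0,\omega_0+\sum_{l<k}\omega_l]$. The final remainder therefore lies in $[0,\omega_0]$, which proves~\eqref{eq:digits}.
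\end{proof}

\begin{theorem}\label{thm:unit}
For every $h\geq2$, the game $\widetilde\mcG_h$ has costs in $\{-1,0,1\}$, and its discount factor has $O(h^3)$ bits. There is a number $\theta$ such that every monotone scheme that outputs $1$ if $v^*_{s_0}\geq\theta$ and $0$ otherwise, for all choices of the costs $\chi_{e,k}\in\{0,1\}$, has size greater than $2^{h-1}$.
\end{theorem}

\begin{proof}
The first statement follows from the construction. Extend the map $\phi$ of Lemma~\ref{lem:digits} to an encoding by letting $\phi(\bot)$ be the all-zeros vector and $\phi(\top)$ the all-ones vector. Given a labeling, set $\chi_{e,k}=\phi_k(c_e)$.

Since $0<F(\gamma^{d_k})<1$, the cheaper path of stage $k$ has discounted cost $\chi_{e,k}F(\gamma^{d_k})$. Both paths have the same length and endpoint, so it is optimal for Player~1 to take the cheaper one. Let $\beta=\gamma^L$. By~\eqref{eq:digits}, a play that takes the cheaper paths and meets the integer labels $c_0,c_1,\ldots$ has discounted cost
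\[
4\gamma^3\omega_0\sum_{k\geq0}\beta^k\bigl(c_k+2W-\varepsilon(c_k)\bigr).
\]
Put $\bar v=v^*_{s_0}/(4\gamma^3\omega_0)-2W/(1-\beta)$. Lemma~\ref{lem:values} gives
\[
\bar v\leq W-1-\frac1{1-\beta}\quad\text{under every selector},\qquad\bar v\geq1-2W-\frac1{4(1-\beta)}\quad\text{under every table}.
\]
We have $1-\beta\leq L\delta\leq1/(4W)$, so the first bound is smaller than the second. Choose $\theta$ so that the corresponding value of $\bar v$ lies strictly between them. A scheme as in the statement then separates. By Theorem~\ref{thm:separation}, its size or its depth exceeds $2^{h-1}$, and in both cases its size does.
\end{proof}

\begin{corollary}\label{cor:unit}
Monotone schemes need $2^{\Omega(n^{1/14})}$ operations in the worst case to compute the value of a discounted TBDG with $n$ states and costs in $\{-1,0,1\}$.
\end{corollary}

\section{Lower bounds for mean-payoff TBDGs}\label{sec:mean}

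For long-run average costs, the largest cost plays the role of the horizon. Say that a scheme \emph{decides} $\mcG_h$ on a set of inputs if it outputs $1$ when $g^*_{s_0}\geq0$ and $0$ otherwise.

\begin{theorem}\label{thm:mean}
Let $h\geq2$.
\begin{enumerate}
\item Let $W\geq1$ be an integer. Every monotone scheme that reads the variable costs and decides $\mcG_h$ for all integer costs in $[-2W,2W]$ has size greater than $2^{h-1}$ or depth greater than $W$.
\item Let each variable cost be given by $h+2$ bits, as $c_e=-2^{h+1}+\sum_{k=0}^{h+1}2^k\chi_{e,k}$. Every monotone scheme that reads these bits and decides $\mcG_h$ has size greater than $2^{h-1}$. In particular, this holds for every Boolean circuit with AND and OR gates of fan-in two.
\end{enumerate}
\end{theorem}

\begin{proof}
A round has two actions. By Lemma~\ref{lem:values}, $g^*_{s_0}\leq-1/2$ under every selector and $g^*_{s_0}\geq0$ under every table, whatever costs stand for $\bot$ and $\top$. Hence a scheme that decides $\mcG_h$ separates. For~(i), apply Theorem~\ref{thm:separation} with $\phi(c)=c$, $\phi(\bot)=-2W$ and $\phi(\top)=2W$. For~(ii), take $W=2^{h-1}$ and let $\phi(c)$ list the $h+2$ binary digits of $c+2^{h+1}$. Let $\phi(\bot)$ be the all-zeros vector and $\phi(\top)$ the all-ones vector. This is an encoding, and Theorem~\ref{thm:separation} applies again.
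\end{proof}

The value iteration of Zwick and Paterson~\cite{zp} is a monotone scheme of size $W\cdot\operatorname{poly}(n)$. Part~(i) shows that its linear dependence on $W$ cannot be improved for $W\leq2^{h-1}$. In particular, the restriction to unit weights does make mean-payoff games easy for monotone schemes, in contrast with Corollary~\ref{cor:unit}.

The Boolean function in part~(ii) is monotone, since raising a bit raises a cost. It is computable in polynomial time, because mean-payoff games are~\cite[Theorem~1]{comin}. We obtain the following separation.

\begin{corollary}\label{cor:mean}
Deciding mean-payoff games with $n$ states and costs of $O(n^{1/3})$ bits is possible with Boolean circuits of polynomial size, but it requires monotone circuits of size $2^{\Omega(n^{1/3}/\log^{2/3}n)}$.
\end{corollary}

\section{Conclusions}\label{sec:conclusion}

Monotone update schemes solve deterministic MDPs and forward games in strongly polynomial time. Once cycles may contain states of both players, we have shown that they need $2^{n^{1/3-o(1)}}$ operations, for discounted and for long-run average costs, and superpolynomially many for discounted games with unit weights. Below that size, they cannot avoid a number of sequential steps that is linear in the horizon. Dynamic programming therefore fails at the same boundary at which Dantzig's rule fails~\cite{meisunye,mei}, and it does so for every choice of subproblems and updates.

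The bounds do not apply to strategy iteration, because evaluating a strategy that was selected from the data is not a monotone step. Nor do they apply to extrapolation with negative coefficients or to the recent polynomial algorithms. They show that some step of this kind is necessary. We do not know whether the exponent $1/3$ is optimal. It also remains open whether parity games need monotone circuits of quasipolynomial size. Our argument adds and subtracts potentials, and it does not carry over to priorities.

\end{document}
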